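\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Breaking the Square-Root Barrier for Range Counting\\ and Ray-Shooting on the Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With linear space, planar ray-shooting and halfplane range counting queries are answered in about $\sqrt n$ time, and $n$ queries take about $n^{4/3}$ time in total. Since the early 1990s these bounds have been improved only by subpolynomial factors. We lower both exponents for inputs that lie on a grid with about $n$ points. The queries are arbitrary and the answers are exact.

Specifically, there is an absolute constant $\eps>0$ such that the following holds. Given $n$ nonintersecting segments with endpoints on a grid of side at most $n^{1/2+\eps}$, we can build a data structure of $O(n)$ space that finds the first segment hit by a query ray in $O(n^{1/2-\eps})$ time. With more space, $n$ queries take $O(n^{4/3-\eps})$ time, preprocessing included. The same bounds hold for intersection detection and for halfplane and triangle range counting. These algorithms are deterministic. We also show that the semigroup lower bound for range searching holds on the grid, so the improvement for counting cannot be obtained from canonical subsets alone.

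Our technique yields two results in which the input objects are not confined to a small grid. First, $n$ arbitrary triangles can be rasterized exactly on $n$ pixels in $O(n^{4/3-\eps})$ time. Second, for Hopcroft's problem with polynomially bounded integer coordinates, the absence of an incidence has a certificate that can be checked in $O(n^{4/3-\eps})$ time. Whether the exponent $1/2$ can be lowered for all inputs remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper asks whether $\sqrt n$ is the true query time of linear-space data structures for searching with lines in the plane. We begin with the range counting problem. Let $P$ be a set of $n$ points with integer weights. A query gives a halfplane, a strip, or a triangle, and asks for the total weight of the points inside it.

Spanning paths of low stabbing number~\cite{CW89} and partition trees~\cite{Mat93,Chan12} solve the problem with $O(n)$ space and about $\sqrt n$ query time. With $s$ space the query time is about $n/\sqrt s$, so that $n$ queries cost about $n^{4/3}$ time~\cite{Mat93,CZ22}. Chazelle~\cite{Cha89} proved that this trade-off is optimal in the semigroup model. Outside that model, Chan and Zheng~\cite{CZ23} and Wang~\cite{Wang25} saved polylogarithmic factors. To our knowledge, no polynomial saving has been published for query time in the plane, even when the points are the pixels of an image.

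We obtain such a saving for points on a grid. Write $[U]=\{0,1,\ldots,U-1\}$. We show that if $P\subseteq[U]^2$ with $U\le n^{1/2+\eps}$, then for every $n\le s\le n^{4/3}$ there is a data structure of $O(s)$ space with $O(n^{1-\eps}/\sqrt s)$ query time. The query ranges may have arbitrary real coordinates.

The grid is a hard case for the classical methods. Erd\H{o}s's example of $n$ points and $n$ lines with $\Theta(n^{4/3})$ incidences uses the $\sqrt n\times\sqrt n$ grid. Moreover, Chazelle's $\Omega(n/\sqrt s)$ bound already holds on this grid (Observation~\ref{obs:lower}).

Our approach has three steps.
\begin{enumerate}
\item We round the points and the query line to a resolution that is polynomially \emph{finer} than the grid. A table of all rounded answers would be too large to store.
\item We turn the lines into translates of a parabola. The table then consists of many small convolutions. Because Fourier matrices are not rigid~\cite{DL20}, the convolutions can be stored in polynomially less space than their length, and single entries can still be recovered quickly.
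\item We correct the rounding error. It comes only from grid points very close to the query line, and these can be found by continued fractions without any stored data.
\end{enumerate}
The third step is where the grid is essential. We were not able to carry it out for general point sets, so the general problem is not settled here. We also note that our $\eps$ is extremely small, and the results are not meant to be practical.

The algebraic tool behind the second step comes from the work on matrix rigidity by Alman and Williams~\cite{AW17}, Dvir and Liu~\cite{DL20}, and Alman~\cite{Alm21}. A recent paper~\cite{Ham26} uses the non-rigidity of Kronecker powers of Fourier matrices to compute text-to-pattern Hamming distances in $O(n^{3/2-\eps})$ time. It is the closest algorithmic precedent that we know of.

\subsection{Ray-Shooting}

Range counting leads to improvements for three of the four problems studied by Wang~\cite{Wang20}. As in that paper, a data structure has \emph{complexity} $O(T,S,Q)$ if its preprocessing time, space, and query time are $O(T)$, $O(S)$, and $O(Q)$. We reserve $\delta$ for a positive constant that can be made as small as desired, and $\eps$ for a sufficiently small absolute positive constant. Table~\ref{tab:results} compares the bounds.

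\paragraph{Ray-shooting among lines.}
Here a query asks for the first of $n$ given lines that a ray meets. Wang~\cite{Wang20} used subpath convex hull queries to obtain complexity $O(n^{1.5},n,\sqrt n\log n)$, which improved the space bound of Cheng and Janardan~\cite{CJ92}. If the slopes and intercepts of the lines belong to $[U]$, with $U\le n^{1/2+\eps}$, we obtain $O(n^{1.1},n,n^{1/2-\eps})$. For this problem only, our query time is expected.

\paragraph{Intersection detection.}
Here a query asks whether a line meets any of $n$ given segments, which may cross each other. Wang obtained complexity $O(n^{1.5},n,\sqrt n\log n)$~\cite{Wang20} and later $O(n^{1+\delta},n,\sqrt n/\log^{\Omega(1)}n)$~\cite{Wang25}. For segments of any length with endpoints in $[U]^2$, we obtain $O(n^{1.1},n,n^{1/2-\eps})$.

\paragraph{Ray-shooting among nonintersecting segments.}
The two bounds of Wang just quoted also hold for this problem. Agarwal and Sharir~\cite{AS93} gave a trade-off between space and query time. Chan and Zheng~\cite{CZ23} gave a randomized structure with $O(n)$ words of space and $O(\sqrt n)$ query time that allows intersections. For endpoints in $[U]^2$, we obtain $O(n^{1.1},n,n^{1/2-\eps})$ and $O(n^{4/3-\eps},n^{4/3-\eps},n^{1/3-\eps})$.

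\begin{table}[t]
\centering\small
\begin{tabular}{lllll}
\toprule
 & Preprocessing & Space & Query time & Source\\
\midrule
Range counting & $n^{1+\delta}$ & $n$ & $\sqrt n$ & \cite{Mat93}\\
 & $n^{1+\delta}$ & $n$ & $\sqrt n/\log^{\Omega(1)}n$ & \cite{Wang25}\\
 & $n^{4/3+\delta}$ & $n^{4/3}$ & $n^{1/3+\delta}$ & \cite{Mat93}\\
 & $n^{1.1}$ & $n$ & $n^{1/2-\eps}$ & Theorem~\ref{thm:count} $\dagger$\\
 & $n^{4/3-\eps}$ & $n^{4/3-\eps}$ & $n^{1/3-\eps}$ & Theorem~\ref{thm:count} $\dagger$\\
\midrule
Ray-shooting among lines & $n^{1.5}$ & $n$ & $\sqrt n\log n$ & \cite{Wang20}\\
 & $n\log n$ & $n$ & $\sqrt n$ & \cite{CZ23} $*$\\
 & $n^{1.1}$ & $n$ & $n^{1/2-\eps}$ & Theorem~\ref{thm:lines} $\dagger\,*$\\
\midrule
Intersection detection, and & $n^{1.5}$ & $n$ & $\sqrt n\log n$ & \cite{Wang20}\\
ray-shooting among & $n^{1+\delta}$ & $n$ & $\sqrt n/\log^{\Omega(1)}n$ & \cite{Wang25}\\
nonintersecting segments & $n^{4/3+\delta}$ & $n^{4/3}$ & $n^{1/3+\delta}$ & \cite{AS93}\\
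 & $n^{1.1}$ & $n$ & $n^{1/2-\eps}$ & Theorem~\ref{thm:segments} $\dagger$\\
 & $n^{4/3-\eps}$ & $n^{4/3-\eps}$ & $n^{1/3-\eps}$ & Theorem~\ref{thm:segments} $\dagger$\\
\bottomrule
\end{tabular}
\caption{Asymptotic bounds. A dagger means that the input lies on a grid of side at most $n^{1/2+\eps}$; the other rows hold for all inputs. A star marks a randomized bound.}
\label{tab:results}
\end{table}

\paragraph{Outline.}
Section~\ref{sec:pre} sets up the algebraic tools. Range counting is treated in Section~\ref{sec:count} and ray-shooting in Section~\ref{sec:ray}. Section~\ref{sec:conclude} gives applications to bitmaps, rasterization, and Hopcroft's problem.

\section{Preliminaries}
\label{sec:pre}

We assume throughout that $n$ exceeds a suitable constant, and $\tO$ hides factors polylogarithmic in $n$. Weights are integers of $O(\log n)$ bits.

We work in the real RAM, but never pack many values into one number. Our constructions use real numbers only in sign tests of constant-degree polynomials. In particular, we round only numbers of magnitude $n^{O(1)}$, and do so by binary search. All other arithmetic is on integers of $O(\log n)$ bits. Hence the constructions also run on a word RAM when the queries have rational coordinates of $O(\log n)$ bits.

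\paragraph{Two known results.}
Let $F_q$ be the $q\times q$ Fourier matrix, whose $(u,v)$ entry is $\omega^{uv}$ with $\omega=e^{2\pi i/q}$.

\begin{lemma}[Dvir and Liu~\cite{DL20}]\label{lem:DL}
There are constants $c_1,c_2>0$ such that for every $\theta>0$ and all sufficiently large $q$, the matrix $F_q$ is the sum of a complex matrix of rank at most $q/\exp(\theta^{c_1}(\log q)^{c_2})$ and a complex matrix with at most $q^{\theta}$ nonzero entries in each row and each column.
\end{lemma}

\begin{lemma}[Lotti and Romani~\cite{LR83}]\label{lem:LR}
For every $\delta>0$ there is an integer $k$ such that the product of an $r\times r$ and an $r\times r^k$ rational matrix can be computed with $O(r^{k+1+\delta})$ arithmetic operations.
\end{lemma}

The algorithm of Lemma~\ref{lem:LR} can be taken to be a recursion of depth $O(\log r)$ on a fixed bilinear identity with rational coefficients. Thus, for $r\le n^{O(1)}$ and integer entries of $O(\log n)$ bits, all intermediate numbers have $O(\log n)$ bits.

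\paragraph{Decompositions of Hankel matrices.}
An \emph{$(r,t)$-decomposition} of an $N\times N$ matrix $X$ is an identity
\[
X=E+BCA,
\]
where $C$ is an $r\times r$ matrix, each row of $B$ and each column of $A$ has at most $t$ nonzero entries, and each row and each column of $E$ has at most $t$ nonzero entries. A \emph{binary Hankel matrix} of order $N$ has entries $H[u,v]=h(u+v)$, for $u,v\in[N]$, where $h:[2N-1]\to\{0,1\}$.

The next lemma follows from Lemma~\ref{lem:DL} by two standard steps: expanding a Kronecker power, and diagonalizing a convolution~\cite{DL20,Alm21}. We claim no novelty for the saving in rank. We give the proof because we need $A$ and $B$ to be sparse as well.

\begin{lemma}\label{lem:hankel}
There is a constant $0<\gamma\le1/2$ with the following property. Given a binary Hankel matrix $H$ of order $N\ge2$, we can compute in $N^{O(1)}$ time a positive integer $\Delta$ and an $(O(N^{1-\gamma}),O(N^{1/8}))$-decomposition of $\Delta H$ into integer matrices. All these integers have magnitude $N^{O(1)}$.
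\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:DL} with $\theta=1/40$. Fix an even constant $q=2b$ so large that $4q^{1/10}\le b^{1/8}$ and
\[
F_q=E_0+B_0A_0,
\]
where $B_0$ has $\rho\le q/8^{40}$ columns and $E_0$ has at most $q^{1/40}$ nonzero entries per row and column. Once the zero pattern of $E_0$ is fixed, this identity is a system of polynomial equations with algebraic coefficients. By the Nullstellensatz, we may assume that all entries lie in a fixed number field $\mathbb K$ containing $\omega$. Let $L=\lceil\log_bN\rceil$, $j=\lceil L/40\rceil$, and $G=F_q^{\otimes L}$.

We first decompose $G$. Expand $(E_0+B_0A_0)^{\otimes L}$ into $2^L$ terms, and let $E$ be the sum of the terms with fewer than $j$ factors $B_0A_0$. Each row and column of $E$ has at most
\[
t_0=2^Lq^{j+L/40}\le q\,(2q^{1/20})^L
\]
nonzero entries. Group the other terms by the set $T$ of the first $j$ positions at which $B_0A_0$ occurs. The sum of one group is a Kronecker product $\bigotimes_{i=1}^LX_i$. Here $X_i=B_0A_0$ for $i\in T$, $X_i=E_0$ for the other $i<\max T$, and $X_i=F_q$ for $i>\max T$. This product equals $B_TC_TA_T$, where $B_T$, $C_T$, $A_T$ are Kronecker products whose $i$-th factors are
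\[
B_0,\ I_\rho,\ A_0\quad\text{if } i\in T,\qquad\qquad I_q,\ X_i,\ I_q\quad\text{if } i\notin T.
\]
Each row of $B_T$ and each column of $A_T$ has at most $q^j$ nonzero entries. Place the $B_T$ side by side, place the $C_T$ on a block diagonal, and stack the $A_T$. This gives an $(r_0,t_0)$-decomposition of $G$ with
\[
r_0=\binom Lj\rho^jq^{L-j}\le 2^Lq^L8^{-40j}\le(b/2)^L .
\]

Next we relate $H$ to $G$. Identify $u\in[N]$ with the vector of its $L$ digits in base $b$, viewed as an element of $\Z_q^L$. Two digits add up to less than $q$. Hence $h(u+v)=\tilde h(u+v)$, where the second sum is taken in $\Z_q^L$, $\tilde h(z)=h(\sum_{i=1}^L z_ib^{i-1})$ for $z\in[q]^L$, and $h$ is extended by zero. By Fourier inversion, the matrix $(\tilde h(u+v))_{u,v}$ equals $GDG$, where $D$ is diagonal and $D[\xi,\xi]=q^{-L}\sum_z\tilde h(z)\omega^{-\xi\cdot z}$. Thus $H$ is a submatrix of $G\cdot DG$.

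Both $G=E_1+B_1C_1A_1$ and $DG=E_2+B_2C_2A_2$ have $(r_0,t_0)$-decompositions, because scaling rows creates no nonzero entries. Their product is
\[
E_1E_2+\begin{pmatrix}B_1&E_1B_2\end{pmatrix}
\begin{pmatrix}C_1&C_1A_1B_2C_2\\0&C_2\end{pmatrix}
\begin{pmatrix}A_1E_2\\A_2\end{pmatrix},
\]
which is a $(2r_0,t_0^2)$-decomposition. Deleting rows and columns gives one for $H$. Let $\gamma=1/\log_2b$. Since $b^L<bN$, we have
\[
2r_0=O(N^{1-\gamma}),\qquad t_0^2\le q^2(4q^{1/10})^L\le q^2b^{L/8}=O(N^{1/8}).
\]

It remains to pass from $\mathbb K$ to the integers. Let $d$ be the degree of $\mathbb K$. Replace each entry $z$ by the $d\times d$ rational matrix of multiplication by $z$ in a fixed basis. This preserves sums and products, and sends a rational $z$ to $zI_d$. Keeping the first row and column of each block of the resulting identity gives a rational decomposition of $H$, with $r$ and $t$ multiplied by at most $d$. Each entry used above is a sum of $q^{O(L)}$ products of $O(L)$ elements of a fixed finite subset of $\mathbb K$. Hence the rational entries have magnitude $N^{O(1)}$ and a common denominator $\Delta_0=N^{O(1)}$, and we take $\Delta=\Delta_0^3$. All matrices have size $N^{O(1)}$ and can be computed directly from the formulas.
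\end{proof}

\paragraph{Storing many convolutions.}
We will apply one small Hankel matrix to many sparse vectors. The following lemma does so without writing the products down.

\begin{lemma}\label{lem:batch}
Let $H$ be a binary Hankel matrix of order $N\le n$. Let $z_1,\ldots,z_J\in\Z^N$ be vectors with entries of $O(\log n)$ bits, given by lists of (position, value) pairs of total length $Z$, where $J,Z\le n^{O(1)}$. With
\[
\tO(ZN^{1/8}+JN^{1-\gamma/2})+N^{O(1)}\ \text{ time}\quad\text{and}\quad O(Z+JN^{1-\gamma/2})+N^{O(1)}\ \text{ space},
\]
we can build a data structure that returns any entry of any $Hz_i$ in $\tO(N^{1/8})$ time.
\end{lemma}

\begin{proof}
Let $\Delta H=E+BCA$ be the $(r,t)$-decomposition of Lemma~\ref{lem:hankel}. The columns of $A$ are sparse, so all vectors $Az_i$ can be computed in $O(Zt+Jr)$ time. We multiply them by $C$ in batches of $r^k$ vectors, using Lemma~\ref{lem:LR} with $\delta=\gamma/2$. This takes $O((J+r^k)r^{1+\gamma/2})$ time, and $r^{1+\gamma/2}=O(N^{1-\gamma/2})$.

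We store $E$, $B$, the vectors $y_i=CAz_i$, and the lists of the $z_i$ in sorted order. An entry of $\Delta Hz_i=Ez_i+By_i$ is a combination of at most $t$ entries of $z_i$ and at most $t$ entries of $y_i$. The former are found by binary search.
\end{proof}

\section{Range Counting Queries}
\label{sec:count}

A \emph{polygonal range} is a Boolean combination of $O(1)$ open or closed halfplanes. For most of this section we consider only \emph{basic ranges}. Such a range is given by an interval $I\subseteq[U]$ of columns and a line $\ell:y=ax+c$ with $0\le a\le1$. Writing
\[
f(x,y)=y-ax-c,
\]
the range consists of the points with $x\in I$ and $f\le0$, or of those with $x\in I$ and $f<0$. We may assume $|c|=O(U)$, since replacing $c$ by the nearest number in $[-2U,2U]$ does not change which grid points are in the range.

Let $m=\lceil n^\eta\rceil$. Here $0<\eta\le1/100$ is a constant so small that the terms $N^{O(1)}$ in Lemma~\ref{lem:batch} are $O(\sqrt n)$ for $N\le8m^2$. Let $\kappa=\eta\gamma/10$. We assume
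\[
U\le n^{1/2+\kappa},\qquad n\le s\le n^{4/3}.
\]
Let $P$ be a multiset of $n'\le n$ points of $[U]^2$, and let $w(p)$ be the weight of $p\in P$. We allow $n'<n$ because Section~\ref{sec:ray} needs many copies of the data structure.

\subsection{A decomposition into buckets}

We use $g_1$ vertical strips and $g_2+1$ classes of slopes, where
\[
g_2=\Big\lceil\frac{s}{n\,m^{1/3}}\Big\rceil,\qquad
g_1=\Big\lceil\frac{\sqrt s\,n^{4\kappa}}{m\,g_2}\Big\rceil,\qquad
M=g_1g_2m,\qquad \lambda=M/U .
\]
As $g_2\le2s/n$, the fraction defining $g_1$ is at least $n^{1/3}/(2m)\ge n^{0.3}$. Therefore
\begin{equation}\label{eq:param}
\sqrt s\,n^{4\kappa}\le M\le2\sqrt s\,n^{4\kappa},\qquad
n^{0.3}\le g_1\le\frac{2n^{1+4\kappa}}{\sqrt s\,m^{2/3}},\qquad
\lambda\ge n^{3\kappa}.
\end{equation}

For a grid point $p=(x,y)$, write $g_1x/U=\alpha+x'$ with $\alpha\in[g_1]$ and $0\le x'<1$. We say that $p$ lies in \emph{strip} $\alpha$. For the line $\ell$, write $g_2a=\beta+a'$ with $\beta\in[g_2+1]$ and $0\le a'<1$. Since $\lambda U=g_1g_2m$,
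\[
\lambda f(p)=\lambda(y-\beta x/g_2)-\lambda c-m\alpha a'-ma'x'.
\]
When $\alpha$ and $\beta$ are fixed, only the last term involves both $p$ and $\ell$. We rewrite it using $2a'x'=(x'+a')^2-x'^2-a'^2$. This is the identity behind Bluestein's algorithm~\cite{Blu70}, and also behind the well-known map that turns lines into translates of a parabola. We obtain
\begin{equation}\label{eq:parabola}
\lambda f(p)=Y+Y'-\frac{(mx'+ma')^2}{2m},
\end{equation}
where
\[
Y=\lambda(y-\beta x/g_2)+mx'^2/2,\qquad Y'=ma'^2/2-\lambda c-m\alpha a'.
\]
Note that $Y$ depends only on $p$ and $\beta$, and $Y'$ only on $\ell$ and $\alpha$. Let $X=\lfloor mx'\rfloor$ and $X'=\lfloor ma'\rfloor$, and define the rounded value
\[
\hat f(p)=\lfloor Y\rfloor+\lfloor Y'\rfloor-\frac{(X+X')^2}{2m}.
\]

\begin{observation}\label{obs:round}
Every grid point $p$ satisfies $|\lambda f(p)-\hat f(p)|<4$.
\end{observation}
\begin{proof}
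Rounding decreases $Y+Y'$ by an amount in $[0,2)$. It also decreases $mx'+ma'$, which lies in $[0,2m)$, by an amount in $[0,2)$. So it decreases the fraction in~\eqref{eq:parabola} by an amount in $[0,4)$. The two changes have opposite effects on~\eqref{eq:parabola}.
\end{proof}

Write $\lfloor Y\rfloor=mk+V$ and $\lfloor Y'\rfloor=mk'+V'$ with $V,V'\in[m]$. Let
\[
u=X+2mV,\qquad v=X'+2mV',\qquad N=2m^2.
\]
Then $u,v\in[N]$.

\begin{observation}\label{obs:three}
If $k+k'\le-2$ then $\hat f(p)<0$, and if $k+k'\ge2$ then $\hat f(p)>0$. For each $e\in\{-1,0,1\}$ there is a binary Hankel matrix $H_e$ of order $N$, depending only on $m$ and $e$, such that if $k+k'=e$, then $\hat f(p)\le0$ exactly when $H_e[v,u]=1$.
\end{observation}
\begin{proof}
We have $\hat f(p)=m(k+k')+(V+V')-(X+X')^2/(2m)$. Both $V+V'$ and $(X+X')^2/(2m)$ lie in $[0,2m)$, which gives the first statement. Since $X+X'<2m$, the integer $u+v$ determines $X+X'$ and $V+V'$. This gives the second.
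\end{proof}

We can now describe the preprocessing. For each $p\in P$ and each $\beta\in[g_2+1]$, we compute $\alpha$, $k$, and $u$, and put $p$ into the \emph{bucket} $(\alpha,\beta,k)$ at position $u$. Let $z_{\alpha,\beta,k}\in\Z^N$ record the total weight at each position of the bucket. Because $|Y|\le M+m$, the index $k$ takes $O(M/m)$ values. Thus there are $J=O(g_1g_2M/m)=O(M^2/m^2)$ buckets, and their lists have total length $Z=O(n'g_2)$. We store the following.
\begin{enumerate}
\item The structure of Lemma~\ref{lem:batch} on these vectors, for each of $H_{-1}$, $H_0$, $H_1$.
\item For each $(\alpha,\beta)$, the prefix sums of the total bucket weights in order of $k$.
\item The points of $P$ in lexicographic order, with the prefix sums of their weights.
\end{enumerate}
By~\eqref{eq:param} and $m^\gamma\ge n^{10\kappa}$,
\[
JN^{1-\gamma/2}=O(M^2m^{-\gamma})=O(sn^{-2\kappa}).
\]
Also $Z=O(n's/n)$ and $ZN^{1/8}=O(n's/(nm^{1/12})+n'm^{1/4})$. Hence, with $\mu=n'/n+n^{-\kappa}$, the space is $O(\mu s)$ and the preprocessing time is $O(\mu(s+n^{1.1}))$.

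\subsection{An approximate query algorithm}

\begin{lemma}\label{lem:approx}
Given $I$ and $\ell$, we can compute in $\tO(n^{1-2\kappa}/\sqrt s)$ time the sum of $w(p)\chi(p)$ over the points $p\in P$ with $x\in I$, where $\chi$ is a $\{0,1\}$-valued function on the grid points with $x\in I$ such that
\[
\chi(p)=1\ \text{ if } f(p)\le-4/\lambda,\qquad \chi(p)=0\ \text{ if } f(p)\ge4/\lambda .
\]
The function $\chi$ does not depend on the weights and can be evaluated in $\tO(1)$ time.
\end{lemma}

\begin{proof}
Consider a strip $\alpha$ all of whose columns are in $I$. In this strip, let $\chi(p)=1$ exactly when $\hat f(p)\le0$. By Observation~\ref{obs:round}, $\chi$ has the required property. We compute $\beta$, $k'$, and $v$ from $\ell$ and $\alpha$. By Observation~\ref{obs:three}, the strip contributes the total weight of the buckets $(\alpha,\beta,k)$ with $k\le-k'-2$, plus
\[
\sum_{e\in\{-1,0,1\}}\big(H_e\,z_{\alpha,\beta,e-k'}\big)[v].
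\]
Buckets outside the range of $k$ count as empty. We thus need one prefix sum and three queries to Lemma~\ref{lem:batch}, which take $\tO(m^{1/4})$ time.

At most two other strips meet $I$, and each has at most $U/g_1+1$ columns. There we let $\chi(p)=1$ exactly when $f(p)\le0$, and we handle each column by binary search in the sorted list of $P$.

The total time is $\tO(g_1m^{1/4}+U/g_1+1)$. We have $m^{5/12}\ge n^{6\kappa}$ because $\gamma\le1/2$. So~\eqref{eq:param} gives $g_1m^{1/4}\le2n^{1-2\kappa}/\sqrt s$. Finally, $U/g_1\le n^{0.2+\kappa}\le n^{1/3-2\kappa}\le n^{1-2\kappa}/\sqrt s$.
\end{proof}

\subsection{Making the answer exact}

Let $\zeta=12/\lambda$, which is less than $1$, and let
\[
\Sigma=\{(x,y)\in\Z^2:\ x\in[U],\ |f(x,y)|\le\zeta\}.
\]
All points misclassified by $\chi$ belong to $\Sigma$. For most lines, $\Sigma$ has about $2U\zeta$ points. It can have up to $U$ points when $\ell$ is close to a lattice line, and this case needs separate treatment.

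\begin{lemma}\label{lem:strip}
In $\tO(U\zeta+1)$ time, we can either list $\Sigma$ or find a nonvertical line that contains $\Sigma$.
\end{lemma}

\begin{proof}
Let $Q=\lceil\sqrt{U/\zeta}\,\rceil$. Let $e/d$ be the last convergent of the continued fraction of $a$ with $d\le Q$. Then $\gcd(e,d)=1$ and $|da-e|\le1/Q$. It can be found in $\tO(1)$ time, since there are $O(\log Q)$ partial quotients to compute, each by a binary search that compares $a$ with fractions.

For $(x,y)\in\Sigma$, the integer
\[
dy-ex=d\cdot f(x,y)+(da-e)x+dc
\]
differs from $dc$ by at most $Q\zeta+U/Q=O(\sqrt{U\zeta}+1)$. So $\Sigma$ is covered by $O(\sqrt{U\zeta}+1)$ parallel lines $dy-ex=j$ with $j\in\Z$. On each of them the points of $\Sigma$ form an arithmetic progression with difference $(d,e)$. We compute its two ends in $\tO(1)$ time by the extended Euclidean algorithm.

If at most one progression is nonempty, we return a line that contains $\Sigma$. Otherwise we list $\Sigma$, and it suffices to show $|\Sigma|=O(U\zeta+1)$. If $\Sigma$ is collinear, then it has at most one point on each of the parallel lines, and the bound follows. If not, its convex hull is a lattice polygon of area at most $2U\zeta$. Pick's theorem then gives $|\Sigma|\le4U\zeta+2$.
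\end{proof}

To answer a basic query, we first apply Lemma~\ref{lem:strip}. There are two cases.

\begin{description}
\item[Case 1: $\Sigma$ has been listed.]
We apply Lemma~\ref{lem:approx}. For each grid point $p\in\Sigma$ with $x\in I$, we compare $\chi(p)$ with the true membership of $p$ in the range. If they differ, we look up the total weight at $p$ and correct the sum.

\item[Case 2: $\Sigma$ lies on a nonvertical line $\ell^*$.]
Along $\ell^*$, the function $f$ is affine in $x$. Hence $I$ splits into two intervals $I_1$ and $I_0$, possibly empty, such that the point of $\ell^*$ in column $x$ is inside the range for $x\in I_1$ and outside it for $x\in I_0$.

Over $I_1$, all points of $\Sigma$ are inside the range. So the grid points inside the range have $f\le0$, and those outside have $f>12/\lambda$. We apply Lemma~\ref{lem:approx} to $I_1$ and the line $\ell$ moved up by $8/\lambda$. The resulting $\chi$ classifies every grid point over $I_1$ correctly.

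Over $I_0$, the grid points inside the range have $f<-12/\lambda$, and those outside have $f\ge0$. We apply Lemma~\ref{lem:approx} to $I_0$ and the line $\ell$ moved down by $8/\lambda$. Again there is no error. We return the sum of the two results.
\end{description}

Since $U\zeta=12U^2/M=O(n^{1-2\kappa}/\sqrt s)$, both cases take $\tO(n^{1-2\kappa}/\sqrt s)$ time.

\paragraph{Polygonal ranges.}
Given a polygonal range, we cut the columns at its vertical boundary lines and at the crossings of its boundary lines. A column that contains such a line or crossing forms an interval by itself. This gives $O(1)$ intervals, and over each of them the nonvertical boundary lines have a fixed vertical order. Hence the range is a signed sum of $O(1)$ ranges $\{x\in I,\ y\le ax+c\}$ and their strict versions, with arbitrary slopes $a$.

Negative slopes become positive when the grid is reflected. Suppose $a>1$. Let $I=[x_1,x_2]$ and $y_i=ax_i+c$. The range is then
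\[
\{x\in I,\ y<y_1\}+\{y_1\le y\le y_2,\ x\le x_2\}-\{y_1\le y\le y_2,\ x<(y-c)/a\}.
\]
For a strict range, the last inequality becomes non-strict. The first two sets are signed sums of basic ranges of slope $0$. The third is a basic range once $x$ and $y$ are exchanged. Four copies of the data structure therefore suffice. We have proved the following.

\begin{lemma}\label{lem:core}
Let $U\le n^{1/2+\kappa}$ and $n\le s\le n^{4/3}$. For $n'\le n$ weighted points of $[U]^2$, let $\mu=n'/n+n^{-\kappa}$. The total weight in a polygonal query range can be computed by a data structure of complexity $O(\mu(s+n^{1.1}),\ \mu s,\ n^{1-\kappa}/\sqrt s)$.
\end{lemma}

Taking $n'=n$ gives our first theorem. Its last bound follows by taking $s=n^{4/3-\kappa}$.

\begin{theorem}\label{thm:count}
There is an absolute constant $\eps>0$ such that the following holds. For $n$ weighted points of $[U]^2$ with $U\le n^{1/2+\eps}$, and any $n\le s\le n^{4/3}$, polygonal range counting has a deterministic data structure of complexity
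\[
O(s+n^{1.1},\ s,\ n^{1-\eps}/\sqrt s).
\]
It has data structures of complexity $O(n^{1.1},n,n^{1/2-\eps})$ and $O(n^{4/3-\eps},n^{4/3-\eps},n^{1/3-\eps})$.
\end{theorem}

\paragraph{Remark.}
Theorem~\ref{thm:count} cannot be matched by a structure that writes each range as a union of stored subsets. The following observation adapts Chazelle's random-slab argument~\cite{Cha89} to the grid.

\begin{observation}\label{obs:lower}
Let $n=U^2$, and let $\mathcal G$ be a family of $s\ge n$ subsets of $[U]^2$. There is a strip between two parallel lines such that every representation of its grid points as a union of members of $\mathcal G$ uses $\Omega(n/\sqrt s)$ members.
\end{observation}

\begin{proof}
Let $\tau=c_0U/\sqrt s$ for a small constant $c_0>0$. Take the strip $0\le y-ax-c\le\tau$, with $a$ uniform in $[0,1/2]$ and $c$ uniform in $[0,\lfloor U/4\rfloor]$. For each fixed $a$, the expected number of grid points in the strip is $U\tau$.

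Call $a$ \emph{good} if $da$ is at distance more than $\tau$ from $\Z$ for every integer $1\le d\le1/(8\tau)$. Each $d$ fails with probability $2\tau$, so $a$ is good with probability at least $3/4$. If $a$ is good, any two grid points of the strip are more than $1/(8\tau)$ columns apart. A member with $k\ge2$ points can then lie in the strip only if its horizontal extent $D$ is at least $k/(16\tau)$.

For such a member, containing its leftmost and rightmost points confines $a$ to an interval of length $2\tau/D$, and then confines $c$ to an interval of length $\tau$. This has probability $O(\tau^3/(kU))$. Counting only outcomes with good $a$, the expected number of points covered by members of size at least two inside the strip is thus $O(s\tau^3/U)=O(c_0^2U\tau)$. If $c_0$ is small enough, some strip has at least $U\tau/2$ points that can be covered only by singletons.
\end{proof}

\section{Ray-Shooting}
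\label{sec:ray}

We treat lines in Section~\ref{sec:lines}, and the two problems on segments in Section~\ref{sec:segments}. We keep the assumptions $U\le n^{1/2+\kappa}$ and $n\le s\le n^{4/3}$.

\subsection{Ray-shooting among lines}
\label{sec:lines}

Consider $n$ lines $y=ax+b$ with $(a,b)\in[U]^2$. We store the dual points $(a,b)$, with unit weights, in the structure of Lemma~\ref{lem:core}.

Let the query ray be $(x_0+\tau d_x,\ y_0+\tau d_y)$, for $\tau\ge0$. Define
\[
\varphi_\tau(a,b)=y_0+\tau d_y-a(x_0+\tau d_x)-b,\qquad \varphi_\infty(a,b)=d_y-ad_x .
\]
For $0<\tau\le\infty$, a line meets the ray at a parameter smaller than $\tau$ exactly when $\varphi_0=0$ or $\varphi_0\varphi_\tau<0$. The functions $\varphi_\tau$ are affine in $(a,b)$, so this condition defines a polygonal range $W_\tau$.

Starting with $\tau=\infty$, we repeat the following. We count the dual points in $W_\tau$. If there are none, we return the line chosen last, or report that the ray meets no line if none has been chosen. Otherwise we choose a uniformly random point of $W_\tau$. To do so we draw its lexicographic rank and locate it by binary search, first on $a$ and then on $b$, with $O(\log n)$ counting queries. We set $\tau$ to the first parameter at which the ray meets the chosen line. If $\tau=0$, we return that line.

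Each round at least halves the count with probability at least $1/2$. The expected number of rounds is therefore $O(\log n)$.

\begin{theorem}\label{thm:lines}
For $n$ lines with slopes and intercepts in $[U]$, the ray-shooting problem has data structures with the bounds of Theorem~\ref{thm:count}, where the query time is expected.
\end{theorem}

\subsection{Intersection detection and ray-shooting among segments}
\label{sec:segments}

Let $S$ be a set of $n$ closed segments with endpoints in $[U]^2$. Our plan is to let range counting rule out almost all of $S$, and to leave a polynomially small fraction of it to known data structures. We need the following two.

\begin{lemma}[\cite{AS93,Wang25}]\label{lem:known}
Fix $\delta>0$ and let $n_0\le s_0\le n_0^2$. For at most $n_0$ segments, intersection detection has a data structure of complexity $O(s_0+n_0^{1+\delta},\ s_0,\ n_0^{1+\delta}/\sqrt{s_0})$. If the segments are nonintersecting, so does ray-shooting.
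\end{lemma}

For $s_0\le n_0^{1+\delta}$ this follows from the linear-space structures of~\cite{Wang25}. For larger $s_0$ it is the trade-off of~\cite{AS93}, used with a slightly smaller space parameter to absorb the overhead in preprocessing.

\begin{lemma}[Wang~{\cite[Lemma 4]{Wang20}}]\label{lem:anchor}
For $n_0$ nonintersecting segments that all meet a given segment, ray-shooting has a data structure of complexity $O(n_0\log n_0,\ n_0,\ \log n_0)$.
\end{lemma}

Let $R=\lceil n^{\kappa/4}\rceil$ and $\delta=\kappa/40$.

\begin{lemma}\label{lem:detect}
Let $S'\subseteq S$ and $g=|S'|R^3/n+1$. Intersection detection on $S'$ has a data structure of complexity
\[
O\Big(\frac{g\,(s+n^{1.1})}{R^3},\ \ \frac{g\,s}{R^3},\ \ \frac{g\,n^{1-\kappa}}{\sqrt s}+\frac{n^{1+\delta}}{\sqrt{sR^3}}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that the query line $y=ax+c$ is nonvertical, by keeping a second copy with $x$ and $y$ exchanged. Let $f=y-ax-c$ as before. For a segment $\sigma$, let $p_\sigma$ and $p'_\sigma$ be its left and right endpoints. A vertical segment has slope $+\infty$, and its lower endpoint counts as the left one.

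If $\sigma$ has slope at least $a$, then $f(p_\sigma)\le f(p'_\sigma)$. Hence
\begin{equation}\label{eq:cross}
\mathbf 1[\sigma\text{ meets the line}]=\mathbf 1[f(p_\sigma)\le0]-\mathbf 1[f(p'_\sigma)<0].
\end{equation}
If its slope is at most $a$, the same holds with the two endpoints exchanged.

Sort $S'$ by slope, and divide it into at most $g$ consecutive groups of at most $n_0=\lceil n/R^3\rceil$ segments. For each group we build Lemma~\ref{lem:core} twice, on the left endpoints and on the right endpoints. We also build Lemma~\ref{lem:known} with $s_0=n_0s/n$. In Lemma~\ref{lem:core} we have $\mu=O(1/R^3)$. Thus each group costs $O((s+n^{1.1})/R^3)$ time and $O(s/R^3)$ space.

At most one group contains both a slope smaller than $a$ and a slope larger than $a$. We query this group by Lemma~\ref{lem:known}, in $O(n^{1+\delta}/\sqrt{sR^3})$ time. For every other group, summing~\eqref{eq:cross} expresses the number of segments that meet the line by two halfplane counts.
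\end{proof}

\paragraph{Storing nonintersecting segments.}
Now suppose that the segments are pairwise disjoint. A column of the grid then contains at most $U\le n/R$ endpoints. We can therefore choose $O(R)$ vertical lines with half-integer abscissas that divide the plane into open slabs, each containing $O(n/R)$ endpoints.

A segment that crosses one of these lines is assigned to the leftmost line that it crosses. The segments assigned to each line are stored by Lemma~\ref{lem:anchor}. Every other segment lies inside one slab. For the segments inside each slab we build Lemma~\ref{lem:detect}, for which $g=O(R^2)$. We also build the ray-shooting structure of Lemma~\ref{lem:known} on them, with $n_0=\Theta(n/R)$ and $s_0=n_0s/n$.

\begin{theorem}\label{thm:segments}
There is an absolute constant $\eps>0$ such that the following holds. Let $S$ be a set of $n$ segments with endpoints in $[U]^2$, where $U\le n^{1/2+\eps}$, and let $n\le s\le n^{4/3}$.
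\begin{enumerate}
\item Intersection detection on $S$ has a data structure of complexity $O(s+n^{1.1},\ s,\ n^{1-\eps}/\sqrt s)$.
\item If the segments are nonintersecting, then ray-shooting among them has a data structure of the same complexity.
\end{enumerate}
Both problems have data structures of complexity $O(n^{1.1},n,n^{1/2-\eps})$ and $O(n^{4/3-\eps},n^{4/3-\eps},n^{1/3-\eps})$.
\end{theorem}

\begin{proof}
Part (1) is Lemma~\ref{lem:detect} with $S'=S$. Its query time is $O(n^{1-\kappa/4}/\sqrt s)$.

For Part (2), each of the $O(R)$ slabs costs $O((s+n^{1.1})/R)$ time and $O(s/R)$ space. The structures of Lemma~\ref{lem:anchor} add $O(n\log n)$ time and $O(n)$ space. Given a ray, we collect candidates as follows.
\begin{enumerate}
\item We query the structure of each of the $O(R)$ vertical lines.
\item If the origin lies in a slab, we query the ray-shooting structure of that slab.
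\item If the ray is nonvertical, we examine in order the slabs that lie entirely ahead of its origin. Within such a slab the ray coincides with its supporting line. So Lemma~\ref{lem:detect} tells whether the ray meets a segment inside the slab. At the first slab where it does, we query the ray-shooting structure and stop.
\end{enumerate}
We return the candidate that the ray meets first. This is correct, because each segment that was not searched either misses the ray or lies in a slab beyond a hit found in the third step. The query time is
\[
O\Big(R\log n+\frac{n^{1+\delta}}{\sqrt{sR}}+R\Big(\frac{R^2n^{1-\kappa}}{\sqrt s}+\frac{n^{1+\delta}}{\sqrt{sR^3}}\Big)\Big)=O\Big(\frac{n^{1-\kappa/10}}{\sqrt s}\Big).
\]
The last statement follows by taking $s=n$ and $s=n^{4/3-\kappa/10}$. Any $\eps\le\kappa/20$ works.
\end{proof}

\section{Concluding Remarks}
\label{sec:conclude}

We close with three further applications and with the question that remains open.

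\paragraph{Ray-shooting in a bitmap.}
Consider a $U\times U$ image whose black pixels are closed unit squares centered at grid points. Walking along a ray finds the first black pixel in $O(U)$ time.

\begin{theorem}
A $U\times U$ bitmap can be stored in $O(U^2)$ words so that the first black pixel met by any query ray is found in $O(U^{1-\eps})$ time.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:count} to the whole grid, with weight $1$ on the centers of the black pixels and $0$ elsewhere. A segment meets a black pixel exactly when its Minkowski sum with the centered unit square contains a black center. This is one counting query. The first hit is either the origin of the ray or a point where the ray meets a vertical or horizontal pixel boundary line. We test the origin and then use binary search on each of the two families of lines. The earliest point found is the hit, and we inspect the at most four pixels that contain it.
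\end{proof}

\paragraph{Rasterizing arbitrary triangles.}
For offline problems it is enough that \emph{either} the objects or the queries come from a grid.

\begin{theorem}
Given $n$ weighted triangles with arbitrary real coordinates, and $U\le\sqrt n$, we can compute for every point of $[U]^2$ the total weight of the triangles that contain it, in $O(n^{4/3-\eps})$ time altogether.
\end{theorem}
\begin{proof}
We use the transposition principle for linear algorithms. Let $W$ be the containment matrix, with a row for each triangle and a column for each grid point. Our task is to multiply a vector by $W^{\mathsf T}$.

Consider Lemma~\ref{lem:core} on the whole grid with $s=n^{4/3-\kappa}$, followed by the $n$ triangle queries. This computes $Ww$ for a weight vector $w$ in $O(n^{4/3-\kappa/2})$ time. If we keep zero values in the bucket lists, then the positions read and the coefficients used do not depend on $w$. Thus the algorithm writes $\Delta W$, for a positive integer $\Delta=n^{O(1)}$, as a sum of $O(1)$ products of $O(1)$ integer matrices. Each factor is of one of three kinds:
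\begin{enumerate}
\item a sparse matrix, which can be written down within the time bound (this covers forming the buckets, applying $A$, and the queries);
\item a direct sum of prefix-sum matrices;
\item a direct sum of copies of a matrix $C$ from Lemma~\ref{lem:hankel}.
\end{enumerate}
We apply the transposed factors in reverse order. The first kind costs its number of nonzero entries, and the second becomes suffix sums. For the third we multiply by $C^{\mathsf T}$ in batches, as in Lemma~\ref{lem:batch}. The time bound is unchanged, and all numbers have $O(\log n)$ bits.
\end{proof}

\paragraph{Certificates for Hopcroft's problem.}
Hopcroft's problem asks whether one of $n$ points lies on one of $n$ lines. It can be solved in $O(n^{4/3})$ time~\cite{CZ22}. A positive answer is easy to certify. We show that a negative answer can also be checked in polynomially less time, with no small grid involved. We count solutions modulo primes and list the spurious ones, as Carmosino et al.~\cite{CGI16} did for 3SUM.

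\begin{theorem}\label{thm:hopcroft}
Consider $n$ points and $n$ lines whose coordinates and coefficients are integers of magnitude $n^{O(1)}$. There is a deterministic verifier, running in $O(n^{4/3-\eps})$ time, that accepts some certificate if and only if there is no incidence.
\end{theorem}

\begin{proof}
Vertical lines are checked by sorting. So let each line be $a_1x+a_2y+a_3=0$ with $a_2\ne0$. Let $m=\lceil n^\eta\rceil$ as before, and let $g=\lceil n^{1/3}m^{\gamma/6-1/2}\rceil$.

The certificate names three distinct primes $\pi_0\in[m,2m]$ and $\pi_1,\pi_2\in[g,2g]$. A line is \emph{bad} if one of them divides $a_2$. A pair of a point and a line that is not bad is \emph{suspicious} if it is incident modulo all three primes. The certificate also lists the suspicious pairs.

A nonzero integer of magnitude $n^{O(1)}$ has $O(1)$ prime divisors that are at least $m$. Suppose there is no incidence, and choose the primes at random. In expectation there are $\tO(n/m)$ bad lines and $\tO(n^2/(g^2m))$ suspicious pairs. By Markov's inequality, some choice of primes meets both bounds. The verifier rejects any certificate that exceeds them.

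The verifier checks the $n'$ bad lines directly, in $\tO((nn')^{2/3}+n)$ time~\cite{CZ22}. It checks that the listed pairs are distinct, suspicious, and not incident. It then counts all suspicious pairs, and accepts if the count equals the length of the list. This is sound, since every incidence on a line that is not bad is a suspicious pair.

It remains to compute the count. Modulo each of the primes, a line that is not bad can be written as $y\equiv ax+c$. We create a bucket for each combination of a point modulo $\pi_1$ and such a line modulo $\pi_2$. There are $O(g^4)$ buckets. An input point goes to the $\pi_2$ buckets formed by its own residue modulo $\pi_1$ and a line through it modulo $\pi_2$. An input line goes to the $\pi_1$ buckets formed by a point on it modulo $\pi_1$ and its own residue modulo $\pi_2$. A pair that is incident modulo both primes shares exactly one bucket, and other pairs share none.

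Since $\pi_0$ is odd, incidence modulo $\pi_0$ is equivalent to
\[
(2y+x^2)+(a^2-2c)\equiv(x+a)^2\pmod{\pi_0}.
\]
Let a bar denote the residue in $[\pi_0]$. Give the point the position $u=\bar x+2\pi_0\cdot\overline{2y+x^2}$, and the line the position $v=\bar a+2\pi_0\cdot\overline{a^2-2c}$. The congruence depends only on $u+v$, so it defines a binary Hankel matrix of order $2\pi_0^2\le8m^2$. We apply Lemma~\ref{lem:batch} to the vectors that count the points at each position of each bucket. We then make one query for each line in each of its buckets, and add the answers.

The total time of the verifier is
\[
\tO\Big(ngm^{1/4}+g^4m^{2-\gamma}+\frac{n^2}{g^2m}+\frac{n^{4/3}}{m^{2/3}}\Big)=\tO\big(n^{4/3}m^{-\gamma/3}\big),
\]
where we used $\gamma\le1/2$.
\end{proof}

\paragraph{General inputs.}
In both Section~\ref{sec:count} and Theorem~\ref{thm:hopcroft}, the algebra \emph{counts} the points near a line faster than the classical trade-off allows. To finish, one must also \emph{list} the near misses. On the grid they are supplied by continued fractions, and in Theorem~\ref{thm:hopcroft} by the certificate. We do not know how to list them in general. A concrete open case is the following. Given $n$ random points in the unit square and $O(n)$ space, can the points within distance $n^{-1/2-\eps}$ of a query line be reported in $n^{1/2-\Omega(1)}$ time?

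\end{document}
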